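# Cell-like equivalences of manifolds: the sharp dimension, and deformations of bounded volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dranishnikov, Ferry and Weinberger found homotopy equivalences of high-dimensional manifolds that are induced by cell-like maps onto a common compactum but are not homotopic to homeomorphisms. We show that such equivalences exist in dimension five and do not exist in dimension four. We also show that, for smooth manifolds, every equivalence in their classification is realized by Riemannian deformations with a common contractibility function and bounded volume. This answers their Question 1.1.

## 1. Results

All manifolds are oriented, and closed manifolds are connected. A compactum is a compact metric space.

Cell-like maps $q:M\to X$ and $q':N\to X$ from closed $n$-manifolds induce a simple homotopy equivalence $\varphi:N\to M$ with $q\varphi\simeq q'$. Let $\mathcal S^{CE}(M)$ be the set of such classes in the topological structure group $\mathcal S(M)$. Let $\mathbb L$ be the periodic surgery spectrum and $E_2M$ the second Postnikov stage of $M$.

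**Previous results.** The main theorem of Dranishnikov, Ferry and Weinberger identifies $\mathcal S^{CE}(M)$ with the image of the odd torsion under
$$\delta:H_{n+1}(E_2M,M;\mathbb L)\to\mathcal S(M).$$
It is stated for $n\ge7$ in [DFW, Theorem 2.8] and for $n\ge6$ in [DF]. I treat the whole range $n\ge6$ as known. The restriction arises because a 3-dimensional compactum must be embedded in $M$ by general position.

If $X$ is finite-dimensional and $n\ge4$, Quinn's uniqueness of resolutions makes $\varphi$ homotopic to a homeomorphism [Q1, Q3]. Dydak and Walsh [DW] showed that cell-like maps can raise the dimension of a 5-manifold. I know of no earlier result deciding whether $\mathcal S^{CE}$ can be nonzero in dimension four or five.

In [DFW, §6], these equivalences are realized by Gromov–Hausdorff deformations with a common *contractibility function* $\rho$. This means that sufficiently small $r$-balls contract in the concentric $\rho(r)$-balls, where $\rho(r)\to0$ as $r\to0$. Question 1.1 of [DFW] asks whether nonhomeomorphic manifolds can be so deformed with bounded volume. By Greene–Petersen [GP], this is impossible for Hölder $\rho$.

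**New results.**

**Theorem A.** *Let $\pi$ be finitely presented and let $\theta\in H_6(B\pi;\mathbb L)$ have odd order. There is a closed smooth 5-manifold $M$ with fundamental group $\pi$ such that the image of $\theta$ under*
$$H_6(B\pi;\mathbb L)\to L_6(\mathbb Z\pi)\to\mathcal S(M)$$
*lies in $\mathcal S^{CE}(M)$. For every odd prime $p$, one can choose $\pi$ nilpotent and this image of order $p$.*

**Theorem B.** *Let $q:M\to X$ and $q':N\to X$ be cell-like maps from closed 4-manifolds onto any compactum. There are homeomorphisms $h:N\to M$ with $qh$ arbitrarily close to $q'$. In particular $\mathcal S^{CE}(M)$ is trivial.*

So Quinn's finite-dimensionality hypothesis is unnecessary in dimension four and necessary in dimension five.

**Theorem C.** *Let $\varphi:N\to M$ be a homotopy equivalence of closed smooth $n$-manifolds. Assume that $n\ge6$ and $[\varphi]\in\mathcal S^{CE}(M)$, or that $\varphi$ is constructed in Theorem A. There are paths of smooth Riemannian metrics on $M$ and $N$, parametrized by $[0,1)$, which have volume less than $1$, have a common contractibility function, and converge to the same Gromov–Hausdorff limit.*

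Applied to the nonhomeomorphic $S^3$-bundles over $S^4$ in [DFW, Proposition 2.18], this answers Question 1.1 affirmatively.

Theorem A rests on the following codimension-two result.

**Theorem D.** *Let $Z$ be a compactum with $\dim Z\le3$. Suppose that $\check H^3(A,A';\mathbb Z)$ is a divisible odd torsion group for every closed pair in $Z$. Then there are a compactum $Z^*\subset\mathbb R^5$ of dimension at most $3$ and a cell-like map $Z^*\to Z$.*

I do not determine $\mathcal S^{CE}(M)$ for every 5-manifold. Theorem A gives equivalences not homotopic to homeomorphisms, but does not assert that their source and target are nonhomeomorphic.

## 2. Quoted results

Homology of compacta is Steenrod homology, and cohomology is Čech cohomology. For a map $M\to X$, the pair $(X,M)$ means the mapping cylinder pair.

**(F1)** A cell-like map from a manifold is a weak equivalence over every open set. Maps from finite-dimensional spaces to its target lift approximately, relative to given lifts on closed subsets. The target is locally $k$-connected for all $k$ [La; DFW, §2]. Any cell-like map of compacta induces a bijection on homotopy classes of maps to an Eilenberg–MacLane space [DFW, Proposition 3.4].

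**(F2)** Let $m$ be odd, let $h_*$ be $\mathbb L$-homology mod $m$, and put $G=\mathbb Z/m\oplus\mathbb Z[1/m]$. For a finite polyhedral pair $(J,J_0)$, each class in $h_*(J,J_0)$ is the image of a class under a map $(Y,J_0)\to(J,J_0)$ that is the identity on $J_0$. Here $Y$ is a compactum with $\dim_G(Y-J_0)\le2$. This is due to Dranishnikov; see [DFW, Theorem 3.10 and the proof of Proposition 3.5].

**(F3)** If $\dim_{\mathbb Z}Y\le3$ and $\dim_GY\le2$, there is a cell-like map $Z\to Y$ with $\dim Z\le3$ and $\dim_GZ\le2$ (Levin [Le]).

**(F4)** Let $X$ be a locally 1-connected compactum. Given $\epsilon>0$ and a dimension at least five, there is $\eta>0$ such that every $(\eta,1)$-connected $(\eta,h)$-cobordism of that dimension over $X$ has a topological $\epsilon$-product structure [Q1, Q3].

**(F5)** Let $q:M^n\to X$ be cell-like, with $n\ge5$. The germs of continuously controlled structures on its open mapping cylinder inject into $H_{n+1}(X,M;\mathbb L)$, and the image contains all torsion. Each germ is the mapping cylinder of a cell-like map $N\to X$. The resulting element of $\mathcal S(M)$ is obtained by mapping to $H_{n+1}(E_2M,M;\mathbb L)$ and applying $\delta$. On classes coming from $H_{n+1}(X;\mathbb L)$, this is assembly followed by Wall realization.

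For (F5) see [DFW, Propositions 4.5, 5.3, 5.4 and the proof of Theorem 2.8]. This part of their argument needs only $n\ge5$.

## 3. Making multiples of 3-discs disjoint

Fix an open set $W\subset\mathbb R^5$, a map $f$ from $W$ to a metric space, and $\epsilon>0$. A set is *small* if its $f$-image has diameter at most $\Lambda\epsilon$. A homotopy is small if its tracks are. The constant $\Lambda$ is absolute. It increases only boundedly many times, because each step below is performed simultaneously on all objects.

A *marking* of a map $A\to W$ is a small null-homotopy. It gives a path from each point of $A$ to a base point. If $A$ meets a marked object $Q_l$, each intersection point determines a path between the two base points. The index $l$ together with the small homotopy class of this path is the *colour* of the point. When we need colours to be equivalence classes, we fix a small open set in which homotopies are taken.

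A *marked disc* for a loop in $Q_j$ is a disc bounded by the loop over which the marking extends. For such a disc, the colour $(j,\text{trivial path})$ is its *own* colour. All other colours are *foreign*.

Let $H\subset W$ be a thin regular neighbourhood of a finite 2-complex, and put $C=W-\operatorname{int}H$. We take small open sets to be saturated by the fibres of $H$. By general position, 2-complexes in such a set can be pushed into $C$ and made disjointly embedded. Arcs can be made to miss all 3-dimensional objects.

*Tubing* a codimension-two submanifold along an arc, compatibly with orientations, makes the meridians at the two ends equal in the complement. We only tube along arcs over which the marking extends.

**Lemma 1.** *Let $D_j:(D^3,S^2)\to(C,\partial C)$ be finitely many maps with small images, whose boundaries $L_j$ are disjoint embedded spheres. Suppose there are $P>0$ and marked embedded 2-spheres $T_j\subset\operatorname{int}C$ such that $T_j$ misses $D_l$ for $l\ne j$, and meets $D_j$ transversely in $P$ points of the same sign and colour.*

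*Then there are $k>0$ and disjoint compact polyhedra $R_j\subset C$ of dimension at most three with these properties:*

1. *$R_j\cap\partial C$ is a sphere representing $k[L_j]$ in a tubular neighbourhood $V_j\subset\partial C$ of $L_j$, and this sphere is null-homotopic in $R_j$.*
2. *The null-homotopy $D_j$ of $L_j$ extends to a marking of $V_j\cup R_j$.*

**Proof.** We replace multiples of the discs by disjoint 3-manifolds, and then kill their fundamental groups.

**Step 1: disjoint marked 3-manifolds.** The normal Euler number of $L_j$ is zero, since $L_j$ bounds in $C$. By Hirsch–Smale theory we may take the $D_j$ to be generic framed immersions. Their double set consists of disjoint circles.

For a double circle $\gamma$, the loop $\gamma^2$ lifts to one of the discs. Attach a small generic 2-cell in $C$ along $\gamma^2$, and let $\Gamma$ be a regular neighbourhood of the resulting complex. The sets $\Gamma$ for different circles are disjoint, and $\pi_1\Gamma=\mathbb Z/2$.

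Choose a small connected open set $U$ containing $\Gamma$, all $D_l$ that meet $\Gamma$, and the corresponding $T_l$ with their markings. Let $b_l$ be the base point of $D_l$. Over $U$ consider the fibration with fibre
$$F_x=\bigvee_l S^2\wedge\{\text{paths in }U\text{ from }x\text{ to }b_l\}_+.$$
By the Pontryagin–Thom construction, a generic section determines disjoint framed codimension-two submanifolds, indexed by $l$, with null-homotopies in $U$. Conversely, the surfaces $D_l\cap\partial\Gamma$ give a section $s$ over $\partial\Gamma$. The immersed discs extend $s$ over $\Gamma$ as a section of the fibrewise infinite symmetric product.

The telescope of the degree maps of $S^2$ gives the fibrewise rationalization, with fibre $F_{\mathbb Q}$. This is a rational wedge of spheres of dimensions at least two. Hence the homotopy fibre of $F_{\mathbb Q}\to SP^\infty F_{\mathbb Q}$ is 2-connected, and its $\pi_4$ is the span of the Whitehead products $[\pi_2,\pi_3]$.

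The first obstruction to lifting our extension, relative to $\partial\Gamma$, lies in
$$H^4(\Gamma,\partial\Gamma;\mathcal V)=H_1(\Gamma;\mathcal V)$$
for a rational local system $\mathcal V$. This group is zero because $\pi_1\Gamma$ is finite. So $s$ extends rationally off one ball. The remaining obstruction has the form $\sum_\nu[x_\nu,\alpha_\nu]$. Here $\alpha_\nu\in\pi_3F_{\mathbb Q}$, and $x_\nu$ is the generator of $\pi_2F$ specified by an index $l$ and a path class.

For each $\nu$, join $\Gamma$ to a neighbourhood $T_l\times D^3$ of a parallel copy of $T_l$, along an arc in that path class. The fibration is trivial over $T_l\times D^3$. The section defined there by $D_l$ represents $\pm Px_\nu$ on $T_l$. Changing this section on the cocore $D^3$ by $\pm\alpha_\nu/P$ changes the top obstruction by $-[x_\nu,\alpha_\nu]$.

Thus the boundary section extends rationally over the enlarged $\Gamma$. By compactness, it extends integrally after composition with a map of some degree $k_1>0$. Use the same $k_1$ for all circles. On the boundary, this composition replaces each surface by $k_1$ parallel copies.

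Transversality now gives disjoint embedded framed marked 3-manifolds $Q_j$. They agree with $k_1$ parallel copies of $D_j$ outside the enlarged sets $\Gamma$. Tube their components together, and take boundary connected sums so that each $\partial Q_j$ is one sphere.

The sphere $T_j$ meets $Q_j$ in $m=k_1P$ points of one sign and colour. Add tubes identifying the meridians at these points. Since $Q_j$ is connected, we obtain:

> $(*_m)$ For every meridian $x$ of a $Q_j$, the loop $x^m$ bounds a disc in $C-\bigcup Q_l$. In $W$, this disc is small-homotopic rel boundary to the $m$-fold meridian disc.

**Step 2: killing linking numbers.** We next replace the $Q_j$ by disjoint connected framed immersed manifolds with marked images, and $m$ by a multiple, so that $(*_m)$ holds together with:

> $(**_m)$ Each $\pi_1Q_j$ is normally generated by finitely many loops having marked discs whose intersection number in each foreign colour is divisible by $m$.

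Fix a small open set $U_j$ containing $Q_j$ and its marking. Define colours using a larger small set containing every $Q_l$ that meets $U_j$, with its marking. Let $A_j$ be the free $\mathbb Z/m$-module on the foreign colours, modulo the intersection vectors of spheres in $U_j\cap C$ marked in $U_j$.

Intersections of marked discs define a homomorphism
$$\ell_j:\pi_1Q_j\to A_j.$$
Indeed, two marked discs for one loop differ by a marked sphere, and a homotopy in $Q_j$ can be pushed off along the framing. The image $G_j$ of $\ell_j$ is a finite abelian group.

Take an even number of copies of the associated $G_j$-cover of $Q_j$, so that the total degree $e$ is independent of $j$. Perturb this cover to a framed immersion in a thin tubular neighbourhood of $Q_j$. Near the boundary it has the form
$$S^2\times\{e\text{ parallel strands}\}\subset S^2\times(I\times D^2).$$
Join its boundary spheres by boundary connected sums.

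Each strand $a$ has a label in $G_j$. A path in the cover from strand $a$ to strand $a'$ projects to a loop whose $\ell_j$-value is the difference of the labels. The strands can be paired so that partners have opposite labels. We may therefore lift the labels to integer vectors $z_a$, indexed by foreign colours, with $\sum_a z_a=0$.

The fundamental group of the new manifold is generated by finitely many loops that enter along a strand $a$, follow a path in the cover, and return along a strand $a'$. For each one, choose a marked disc for the projected loop with intersection vector congruent to $z_{a'}-z_a$ mod $m$. Complete it by a band between the two strands. We take the boundary collars so short that only these bands enter them. Against the new manifolds, the disc has intersection vector $e(z_{a'}-z_a)$ mod $em$.

For each colour $\chi=(l,\omega)$ occurring in the $z_a$, choose a circle $c_\chi\subset I\times D^2$ winding $ez_a(\chi)$ times around strand $a$. Put different circles in disjoint slabs. Tube $S^2\times c_\chi$ to the $l$-th manifold along an arc representing $\omega$. With the appropriate orientation, it meets the band between $a$ and $a'$ with total intersection
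$$-e\bigl(z_{a'}(\chi)-z_a(\chi)\bigr),$$
in colour $\chi$. This cancels the preceding intersection vector mod $em$.

The only new fundamental group generators are the circles $c_\chi$. Each bounds a singular disc in its slab. Apart from its own colour, that disc meets only the strands, in a single colour, with total intersection $\sum_a ez_a(\chi)=0$. This proves $(**_{em})$.

Near the boundary connected sums, all $e$ sheets have the same meridian $y$. The old meridian is therefore conjugate to $y^e$. The discs in $(*_m)$ can be kept clear of all the modifications, so $(*_{em})$ holds. Rename the new manifolds $Q_j$ and the new exponent $m$.

**Step 3: killing the loops.** Let $\lambda$ be one of the loops in $(**_m)$, pushed off $Q_j$, and let $\Delta$ be its marked disc. In $C-\bigcup Q_l$, the loop $\lambda$ is a product of based meridians, one for each intersection point of $\Delta$. Include also a meridian $x_0$ of own colour at the base point.

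Two of these meridians with the same colour are conjugate by a loop running through $\Delta$ and along some $Q_l$. By the definition of colour, that loop bounds a small disc. So it too is a product of based meridians. Let $\mathcal X$ be the finite set of all meridians just mentioned.

If the elements of $\mathcal X$ commuted, the meridians of $\Delta$ with equal colours would be equal. Then $(*_m)$ and $(**_m)$ would make $\lambda$ a power of $x_0$. We now force this commutation.

Replace every $Q_l$ by $m$ very close parallel copies, joined by boundary connected sums. Tube consecutive copies together near each $x\in\mathcal X$. Then $x=y^m$ for a meridian $y$ of one copy, and the old relation $x^m=1$ still holds.

A finger move of a manifold through itself makes the two meridians joined by its guiding arc commute. Given $x=y^m$ and $x'=y'^m$ in $\mathcal X$, use such moves to impose
$$[y,y^{x'}]=1,\qquad [y',y'^{\,y}]=1.$$
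These are Milnor's link-homotopy relations. The guiding loops are conjugates of meridians, so they have small null-homotopies in $W$. Hence the images remain marked. The guiding arcs miss all discs already chosen.

The element $[y,x']$ now commutes with both $y$ and $x'$. Therefore
$$[x,x']=[y,x']^m=[y,x'^m]=1.$$
Make these moves for all the loops $\lambda$ simultaneously.

A suitable push-off of every parallel copy of $\lambda$ now bounds a disc in the complement. That disc is marked: each relation used deforms in $W$, rel boundary, into the contractible abstract complex formed by $\Delta$, the discs for the conjugating loops, and the based meridian discs. The additional loops created by the tubes bound thin strips between consecutive parallel copies.

Put all these discs in general position. Let $R_j$ be the image of the new $Q_j$ together with its discs. The $R_j$ are disjoint, and they satisfy (2).

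The abstract union of $Q_j$ and its discs is simply connected. The sphere $\partial Q_j$ is null-homologous in it, hence null-homotopic by Hurewicz. This proves (1), with $k$ the product of the three multiplicities used. ∎

## 4. Proof of Theorem D

We iterate a controlled van Kampen argument. In the metastable range, a strategy of this kind appears in Melikhov–Shchepin [MS]. Here Lemma 1 supplies the missing codimension-two step.

### 4.1. Model complexes

Let $B_0$ be a finite simplicial complex of dimension at most three. Form $K$ from its 2-skeleton by attaching a triangulated 2-sphere $S_j$ at a vertex of each 3-simplex $\sigma_j$. Let $B(P,k)$ be obtained from $K$ by attaching a 3-cell along
$$k([\partial\sigma_j]-P[S_j])$$
for each $j$. We call it a *model complex*. There are natural maps $B(P,k)\to B(P,1)\to B_0$.

*For every map $\alpha:Z\to B_0$, there is an odd $P$ such that, for all $k$, the map $\alpha$ lifts to $B(P,k)$ up to moving points within simplices.*

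To see this, let $u_j\in\check H^3(\alpha^{-1}\sigma_j,\alpha^{-1}\partial\sigma_j)$ be the pulled-back orientation class. Choose an odd $P$ annihilating all $u_j$. The subcomplex replacing $\sigma_j$ is simply connected, with $\pi_2=\mathbb Z\oplus\mathbb Z/k$ and $[\partial\sigma_j]=(P,1)$. The only extension obstruction is $(Pu_j,\,u_j\bmod k)$. It vanishes by the choice of $P$ and by divisibility.

### 4.2. The intersection cocycle

Let $g:B\to W$ be a map of a model complex with small cell images. We use cochains on $B\times B$ that record paths. Such a cochain is an integer combination of triples $(a,b,\omega)$, where $a,b$ are oriented cells and $\omega$ is a small path from $g(a)$ to $g(b)$. Equalities are understood up to small homotopies of the paths. In this section $\delta$ denotes the usual product coboundary, with paths extended inside cells.

Take two close generic approximations $g,\bar g$. Counting the points of $g(a)\cap\bar g(b)$, for $\dim a+\dim b=5$, gives a cocycle $c(g)$. It is the pull-back of the Thom class of the diagonal, with paths recorded.

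A small homotopy changes $c(g)$ by the coboundary of the cochain counting crossings with $\dim a+\dim b=4$. Up to such coboundaries, $c$ is natural under precomposition with cellular maps.

Embed $Z$ in the Hilbert cube $I^\infty\subset\ell^2$. A *stage of size $\epsilon$* consists of a compact 5-manifold $W\subset\mathbb R^5$, a model complex $B$, and maps
$$Z\xrightarrow{\alpha}B\xrightarrow{g}\operatorname{int}W,\qquad f:W\to I^\infty,$$
subject to two conditions:

- $f(W)$ lies within $\epsilon$ of $Z$, and $fg\alpha$ moves points less than $\epsilon$.
- $c(g)$ is a coboundary, and all cells, paths and homotopies involved in this assertion have $f$-diameter less than $\epsilon$.

A ball $W$, a point $B$, and a constant $f$ give an initial stage.

**Proposition 2.** *There is an absolute constant $\Lambda$ with the following property. Given a stage of size $\epsilon$, an extension $\bar\alpha$ of $\alpha$ to a neighbourhood of $Z$, and $\epsilon'>0$, there is a stage $(W',B',\alpha',g',f')$ of size $\epsilon'$ such that:*

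1. *$W'\subset\operatorname{int}W$, and $W'$ maps to a 3-dimensional polyhedron with fibres of Euclidean diameter less than $\epsilon'$.*
2. *The inclusion $W'\to W$ is homotopic to $g\bar\alpha f'$, with tracks of $f$-diameter less than $\Lambda\epsilon$.*

**Proof.** Closely approximate the inclusion of $Z$ by $Z\to B_0\xrightarrow{\iota}I^\infty$, with $\dim B_0\le3$. Subdivide $B_0$ very finely, and choose $P$ as in §4.1. Let $g_1:B(P,1)\to W$ be the composite of the projection to $B_0$ with $g\bar\alpha\iota$. By naturality, $c=c(g_1)$ is a coboundary.

There are now two scales. *Small* refers to $f$ and $\epsilon$. *Local* refers to sets lying over a bounded combinatorial neighbourhood of a simplex of $B_0$, or over a contractible subcomplex containing such a neighbourhood. We enlarge local sets only boundedly many times. By local contractibility of $B_0$, a sufficiently fine subdivision makes all their $\iota$-images as tiny as desired.

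A cochain is local if its paths are images of local paths in $B(P,1)$. Up to local homotopy, such a cochain is determined by its underlying integer cochain.

**Step 1: algebra.** Make $g_1|K$ an embedding, with thin regular neighbourhood $H$. Arrange that each 3-cell consists of a local collar in $H$ and a smaller disc $D_j$, whose boundary $L_j$ lies in $\partial H$. The interior of $D_j$ meets $K$ transversely in its 2-simplices. Let $\kappa$ be the $(3,2)$-cochain counting these points.

Choose a meridian 2-sphere $T_j\subset\partial H$ of a 2-simplex $\tau_j\subset S_j$. We may assume that it meets $L_j$ in $P$ points of one sign and misses the other $L_l$.

Write $*$ for transposition of the two cells and reversal of the path. Let $\Theta$ be minus the graded transposition. The minus sign appears because switching factors reverses the normal orientation of the diagonal in dimension five. We have
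$$c=c_H+\kappa-\kappa^*,$$
where $c_H$ counts intersections involving the collars and is local. Interchanging the two close approximations shows that $c-\Theta c$ is the coboundary of a local cochain.

I claim that
$$c=\delta(t+\Theta t+l),\qquad l\text{ local}.\tag{1}$$
Since $c$ is a coboundary, the preceding observation puts $2c$ in this form. As $P$ is odd, it suffices to do the same for $P^2c$.

Define $s:C^3\to C^2$ by sending the dual of the $j$-th 3-cell to $\pm$ the dual of $\tau_j$, so that $\delta s=P$. The cocycle equation for $c$ reads
$$(1\otimes\delta)c_{32}=(\delta\otimes1)c_{23}=:\lambda.$$
Direct substitution gives $P^2c=\delta w$, where
$$w=P(s\otimes1)c_{32}+P(1\otimes s)c_{23}-(s\otimes s)\lambda.$$
Modulo local cochains, $c_{23}=-c_{32}^*$ and hence $\lambda=-\lambda^*$.

It follows that $\lambda=\mu-\mu^*$ modulo local cochains. For distinct 3-cells, take the entries above the diagonal. A diagonal entry lies in the group ring of the fundamental group of a small open set. Its coefficients at $\omega$ and $\omega^{-1}$ are opposite when $\omega\ne1$, and its identity term is local. So it has the required form too.

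On $(2,2)$-cochains, $\Theta$ is $-*$. Hence $w$ has the form $t+\Theta t+l$, which proves (1).

**Step 2: clearing the 2-skeleton.** We may assume that $t$ has only terms of bidegrees $(2,2)$ and $(3,1)$. For each term $(a,b,\omega)$, perform van Kampen's move: push the interior of $a$ along $\omega$ across $b$. This changes $c$ by $\pm\delta(1+\Theta)(a,b,\omega)$, up to local coboundaries. Thus we can arrange that $c=\delta l$ with $l$ local.

Now $\kappa$ equals a local cochain. Adding the corresponding nearby meridian spheres to the $L_j$ transfers these terms from $\kappa$ to $c_H$. This does not affect the intersections with the $T_j$.

So we may assume $\kappa=0$. The points of $D_j\cap K$ then cancel in pairs, with Whitney circles that have small null-homotopies. The Whitney discs miss $K$ in their interiors, by general position. Push the $D_j$ across them, allowing the $D_j$ to intersect each other.

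We have arranged that $D_j\subset W-\operatorname{int}H$ and
$$c_H=\delta l.\tag{2}$$
Both sides of (2) are local, so it holds using only local homotopies in $H$. We may now shrink $H$ as much as we wish.

**Step 3: embedding the boundary spheres.** We work locally in the 4-manifold $\partial H$. Since $K$ has codimension three, local loops in $\partial H$ lie in simply connected local sets.

All numbers $L_j\cdot L_l$ vanish, since the spheres bound outside $H$. Represent the spheres by immersions with algebraically cancelling double points. Remove these points in pairs by tubing. This gives disjoint embedded surfaces $\Sigma_j$, locally homologous to $L_j$, with trivial normal bundles.

Tube together $P$ parallel copies of $\Sigma_j$ to obtain $\Sigma'_j$. It meets $T_j$ in $P^2$ points. Let $a_\nu,b_\nu$ be a symplectic basis for $H_1\Sigma_j$, with copies $a_\nu^i,b_\nu^i$. The classes
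$$\sum_{i=1}^P a_\nu^i,\qquad b_\nu^i-b_\nu^{i+1}\quad(1\le i<P)$$
form a basis of a Lagrangian summand of $H_1\Sigma'_j$. Represent them by disjoint simple closed curves.

Each curve bounds a local 2-chain, hence a local immersed disc, whose intersection number with every other $\Sigma'_l$ is divisible by $P^2$. For the first kind of curve, both the chain and the other surface have been multiplied by $P$. For the second kind, the two contributions cancel.

Add copies of the $T_l$ to make these numbers zero. Use boundary twists to make the interior intersection number with $\Sigma'_j$ zero as well. We can also correct the framing. Adding $T_j$ and compensating by $P^2$ boundary twists changes the framing obstruction by an odd number, and interior twists change it by two.

Now apply the Norman trick [FQ]. For each disc, take a connected sum of $\partial H$ with $S^2\times S^2$, realized by adding a tiny trivial 2-handle to $H$. Tube the disc into the first factor. Remove all its intersections with surfaces, discs and the $T_l$ by tubing into parallel copies of the second factor. The local homology classes of the $\Sigma'_l$ do not change, because the algebraic intersection numbers were zero.

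Surgery along the resulting disjoint framed discs gives disjoint embedded spheres $L'_j$ in the boundary of the enlarged neighbourhood $H^+$. By Hurewicz, $L'_j$ is locally homotopic there to $PL_j$. The modified $T_j$ meets $L'_j$ in $P^2$ points of one sign, misses the other spheres, and has a small null-homotopy in $W$.

**Step 4: the new stage.** Span $L'_j$ by this homotopy followed by the $P$-fold multiple of $D_j$. Push $T_j$ slightly into the complement of $H^+$. Its intersection points have one colour, by local simple connectivity. Lemma 1 gives $k$ and polyhedra $R_j$.

Let $W'$ be a thin regular neighbourhood of $H^+\cup\bigcup R_j$. Collapsing the thin neighbourhoods proves assertion (1) of the proposition.

Extend the projection $H^+\to B_0$ to $v:W'\to B_0$, sending each $R_j$ into a contractible local set. Put $f'=\iota v$. By Lemma 1(2), the inclusion of $H^+\cup\bigcup R_j$ extends over the cones on the $V_j\cup R_j$. Deforming these cones to the cones on the $L'_j$ shows that the inclusion is small-homotopic to $g\bar\alpha\iota v$. This proves assertion (2).

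Put $B'=B(P,Pk)$, and let $\alpha'$ be the lift from §4.1. Define $g'$ to be $g_1$ on $K$. On the $j$-th 3-cell, use the $Pk$-fold multiple of the old collar, then the local homotopy in $\partial H^+$, and finally the null-homotopy in $R_j$.

Only the old collars contribute to $c(g')$. So $c(g')$ is the pull-back of $c_H$, and it is a local coboundary by equation (2). Local sets have arbitrarily tiny $f'$-images, so we have a stage of size $\epsilon'$. ∎

### 4.3. Passing to the limit

Apply Proposition 2 repeatedly. Put $\Lambda'=2(\Lambda+2)$. Choose $\epsilon_{i+1}<\epsilon_i/2$ so small that $f_ig_i\bar\alpha_i$ is defined, and moves points less than $2\epsilon_i$, on the $\Lambda'\epsilon_{i+1}$-neighbourhood of $Z$. Then $|f_j-f_i|<\Lambda'\epsilon_i$ on $W_j$ for $j>i$.

The set $Z^*=\bigcap W_i$ has dimension at most three. The $f_i$ converge on it to a map $f:Z^*\to Z$.

If $x_i\in W_i$ and $f_i(x_i)\to z$, then every accumulation point of $(x_i)$ lies in $f^{-1}(z)$. Taking $x_i=g_i\alpha_i(z)$ shows that $f$ is onto.

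The set $f_{i+1}(f^{-1}z)$ lies in the convex ball of radius $\Lambda'\epsilon_{i+1}$ about $z$. By Proposition 2(2), the fibre $f^{-1}z$ contracts in the part of $W_i$ lying over a ball of radius $O(\epsilon_i)$ about $z$. By the preceding paragraph, these sets eventually lie in any given neighbourhood of the fibre. So $f$ is cell-like. ∎

## 5. Proof of Theorem A

Let $m$ be the order of $\theta$. Write $\theta$ as the Bockstein of a mod $m$ class on a finite subcomplex of $B\pi$. By (F2), there are a compactum $Y$ with $\dim_GY\le2$, a map $Y\to B\pi$, and a class $y\in H_6(Y;\mathbb L)$ that maps to $\theta$ and satisfies $my=0$.

The coefficient sequence for $\mathbb Z\subset\mathbb Z[1/m]$ gives $\dim_{\mathbb Z}Y\le3$. Take $Z\to Y$ as in (F3). For every closed pair in $Z$,
$$\check H^3(A,A')\otimes G=\check H^3(A,A';G)=0.$$
Thus $\check H^3(A,A')$ is $m$-power torsion and $m$-divisible. It is therefore a divisible odd torsion group.

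Theorem D gives $Z^*\subset\mathbb R^5$. The composite $Z^*\to Z\to Y$ is cell-like, because a cell-like map between finite-dimensional compacta is a shape equivalence over every closed set [La].

Extend $Z^*\to B\pi$ over a compact smooth neighbourhood of $Z^*$, and double that neighbourhood. Perform 0- and 1-surgeries over $B\pi$ to obtain a connected $M$ with $\pi_1M=\pi$. The surgeries can avoid $Z^*$, since a compactum of codimension at least two does not locally separate.

Let $X=M\cup_{Z^*}Y$. The quotient map $M\to X$ is cell-like. By (F1), the classifying map of $M$ factors up to homotopy through $X$, and its restriction to $Y$ is homotopic to the given map. The image of $y$ in $H_6(X,M;\mathbb L)$ is torsion.

By (F5), the image of $\theta$ in $\mathcal S(M)$ is induced by a cell-like map $N\to X$. The manifold $N$ is smoothable, since Wall realization can be done smoothly.

For the last assertion, let $E$ be the circle bundle over $T^2$ with Euler number $p$, and take $B\pi=E\times T^5$. The fibre circle has order $p$ in the reduced stable homotopy group $\pi_1^s(E)=H_1(E)$. Multiply it by the stable fundamental class of $T^5$ and by a generator of $L_0(\mathbb Z)$. This gives $\theta\in H_6(B\pi;\mathbb L)$ with $p\theta=0$.

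The collapse $E\times T^5\to E\wedge S^5$ sends $\theta$ to a nonzero class, because
$$\widetilde H_6(E\wedge S^5;\mathbb L)[1/2]=H_1(E;\mathbb Z[1/2]).$$
Since $E\wedge S^5$ is 5-connected, every map from $M$ to it is null-homotopic. Hence $\theta$ does not come from $H_6(M;\mathbb L)$.

Assembly is an isomorphism for the poly-$\mathbb Z$ group $\pi$ [W, §15B]. The surgery exact sequence now shows that the image of $\theta$ in $\mathcal S(M)$ has order $p$. ∎

## 6. Proof of Theorem B

**Lemma 3.** *Let $A$ be a compactum with $\dim_{\mathbb Z}A\le2$, and let $f:A\to J$ be a map to a finite simplicial complex. Then $K^*(J,J^{(2)})\to K^*(A)$ is zero, where $K^*$ is complex K-theory.*

**Proof.** Order the vertices of $J$, put $A_\sigma=f^{-1}\sigma$, and identify $\partial\Delta^3$ with $\mathbb{CP}^1$. For every simplex $\sigma$ and order-preserving simplicial map $\phi:\sigma\to\Delta^3$, choose
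$$\ell_{\sigma,\phi}:A_\sigma\to\mathbb{CP}^\infty.$$
Require compatibility with restriction to faces, and require $\ell_{\sigma,\phi}=\phi f$ when $\phi$ is not onto. Such choices exist by induction on $\sigma$, because maps to $\mathbb{CP}^\infty$ extend from closed subsets of $A$.

Let
$$T=(\Delta^3\times\mathbb{CP}^\infty)/\{(x,x):x\in\partial\Delta^3\}.$$
Then $T\simeq\mathbb{CP}^\infty/\mathbb{CP}^1$ has no odd K-theory. Write $\mathbf K$ and $\widetilde{\mathbf K}$ for the unreduced and reduced K-theory function spectra. The projection $T\to\Delta^3/\partial\Delta^3=S^3$ induces a map $\widetilde{\mathbf K}(S^3)\to\widetilde{\mathbf K}(T)$. It is null-homotopic, because its source is a free $KU$-module on an odd generator. Fix a null-homotopy.

The maps $\phi$ and $(\phi f,\ell_{\sigma,\phi})$ give a commutative square
$$
\begin{array}{ccc}
\bigvee_\phi\widetilde{\mathbf K}(S^3)&\longrightarrow&\bigvee_\phi\widetilde{\mathbf K}(T)\\
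\downarrow&&\downarrow\\
\widetilde{\mathbf K}(\sigma/\sigma^{(2)})&\longrightarrow&\mathbf K(A_\sigma),
\end{array}
$$
where $\phi$ ranges over the order-preserving surjections. The square is natural under restriction to faces: a summand maps to the base point when $\phi$ ceases to be onto. Our null-homotopy makes the top arrow naturally null-homotopic.

The left arrow is an equivalence. Indeed, $\sigma/\sigma^{(2)}$ has the homotopy type of a wedge of 3-spheres, with homology basis the faces $[0,j_1,j_2,j_3]$. Let $i_r$ be the first vertex at which $\phi$ takes the value $r$. The degree of $\phi$ on such a face is one when
$$i_1\le j_1<i_2\le j_2<i_3\le j_3,$$
and zero otherwise. This matrix is unitriangular.

Take homotopy limits over the face poset. By Mayer–Vietoris, the bottom arrow becomes $\widetilde{\mathbf K}(J/J^{(2)})\to\mathbf K(A)$. This map is therefore null-homotopic. ∎

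It follows that rank, first Chern class and determinant give isomorphisms
$$K^0(A)\cong H^0(A)\oplus H^2(A),\qquad K^1(A)\cong H^1(A).\tag{3}$$
Line bundles and maps to $S^1$ give surjectivity. For injectivity, represent a class with zero invariants on a sufficiently fine nerve. It vanishes on the 2-skeleton, so Lemma 3 applies.

**Proposition 4.** *A cell-like map $q:M^4\to X$ from a closed 4-manifold induces an isomorphism on K-theory.*

**Proof.** We use a dense family of arcs, an idea from Kozlowski–Walsh [KW]. Choose a countable dense subset of $X$ and a countable basis of connected open sets. In each basis element, join every pair of chosen points by an arc. The union $F$ of these arcs has dimension at most one.

Let $A\subset X-F$ be compact and $U\subset X$ open. By local 1-connectivity, a path in $U$ with endpoints outside $A$ can be deformed rel endpoints into $U-A$, using the chosen arcs. So $(U,U-A)$ is 1-connected. By (F1) and duality,
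$$H_c^j(A\cap U)\cong H_{4-j}(q^{-1}U,q^{-1}(U-A))=0\qquad(j\ge3).$$
Thus $\dim_{\mathbb Z}A\le2$.

For closed $A\subset X$, let $\mathcal K^*(A)$ be the relative K-theory of $q^{-1}A\to A$. It is continuous, satisfies Mayer–Vietoris, and vanishes on points. It also vanishes when $A\cap F=\varnothing$. In that case (3) holds for $A$. It holds for $q^{-1}A$ by the Atiyah–Hirzebruch spectral sequence, since $q^{-1}A$ is finite-dimensional and has the same cohomology as $A$.

We prove $\mathcal K^*(A)=0$ by induction on $\dim(A\cap F)$. If a class were nonzero, continuity and Zorn's lemma would give a minimal closed subset $A_0$ on which it is nonzero. This set has at least two points. By the separation theorem of dimension theory, $A_0=A_1\cup A_2$ for proper closed subsets satisfying
$$\dim(A_1\cap A_2\cap F)<\dim(A\cap F).$$
Induction and Mayer–Vietoris contradict minimality. Taking $A=X$ proves the proposition. ∎

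**Proof of Theorem B.** By Proposition 4 and (F1), the mapping cone of $q\times\mathrm{id}_{S^1}$ has zero reduced K-theory and zero reduced integral cohomology. Write it as an inverse limit of finite polyhedra $J_i$.

Let $R$ be $KU$ or $H\mathbb Z$. The module map $R\wedge J_j\to R\wedge J_i$ is an element of $\widetilde R^0(J_j\wedge DJ_i)$, where $D$ denotes Spanier–Whitehead duality. The direct limit of these groups over $j$ is zero, by induction on the cells of $DJ_i$. So the map is null for large $j$.

The spectrum $\mathbb L[1/2]\simeq KO[1/2]$ is a retract of $KU[1/2]$, and $\mathbb L_{(2)}$ is a generalized Eilenberg–MacLane spectrum. Hence the inverse system $\widetilde H_*(J_i;\mathbb L)$ is pro-zero. The Milnor sequence gives
$$H_*(X\times S^1,M\times S^1;\mathbb L)=0.$$

By (F5), the mapping cylinders of $q\times\mathrm{id}$ and $q'\times\mathrm{id}$ are homeomorphic near $X\times S^1$, relative to that set. Their levels therefore cobound arbitrarily thin h-cobordisms. By (F4), there are homeomorphisms $N\times S^1\to M\times S^1$ arbitrarily close to the identity over $X\times S^1$.

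Lift such a homeomorphism to $\tilde h:N\times\mathbb R\to M\times\mathbb R$. The region between $M\times\{0\}$ and $\tilde h(N\times\{1\})$ is an h-cobordism. The two product structures give deformation retractions with arbitrarily small tracks in $X$. Its control map is $(\eta,1)$-connected for arbitrarily small $\eta$, because $q$ is cell-like.

The five-dimensional case of (F4) gives the required homeomorphism $h$. When $qh$ is sufficiently close to $q'$, (F1) shows that $h$ is homotopic to the induced equivalence. ∎

## 7. Proof of Theorem C

### 7.1. Confining the nontrivial fibres

We first realize $\varphi$ by $q:M\to X$ and $q':N\to X$ such that all nontrivial fibres of $q$ lie in a compact set $Z$ with $\dim Z\le n-2$. In the situation of Theorem A, take $Z=Z^*$.

For $n\ge6$, the known classification writes $[\varphi]$ as $\delta$ of the Bockstein of a class $\beta\in h_{n+2}(E_2M,M)$, for some odd modulus. Let $M_0$ be the $(n-3)$-skeleton of $M$. The coefficients of $h_*$ lie in degrees divisible by four, so $h_{n+1}(M,M_0)=0$. Thus $\beta$ lifts to $h_{n+2}(E_2M,M_0)$.

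Apply (F2) to this lift, obtaining $Y_0\supset M_0$. Run the proof of [DFW, Proposition 3.5] with the compactum $Y_0\cup_{M_0}M$. That proof takes a resolution $Z_1\to Y_0\cup M$ that is one-to-one over $M$, with $\dim(Z_1-M)\le3$. It then constructs a retraction $r:Z_1\to M$ that is injective on $Z_1-M$. The result is a cell-like map $q$ that realizes $\beta$ and has all its nontrivial fibres in $r(Z_1-M)$.

The set $Z=M_0\cup r(Z_1-M)$ is compact, being the $r$-image of the preimage of $Y_0$. By the countable sum theorem, its dimension is at most $n-3$. Now (F5) gives $q'$.

Put $Y=q(Z)$ and $O=M-Z=X-Y$. The set $O$ is dense in $X$. By (F1) and the codimension of $Z$, its intersection with each connected open subset of $X$ is connected.

### 7.2. Shortcuts

For a Lipschitz map $F$ from an $n$-manifold to Hilbert space, let $\operatorname{vol}F$ be the integral of its $n$-dimensional Jacobian. We use a version of the shortcuts of Ferry–Okun [FO].

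Suppose $F$ is smooth, and we wish to change it along an embedded arc by a smooth function $v$ with finite-dimensional range. Extend $v$ near the arc. Add $\chi_rv$ to $F$, where $\chi_r$ is a radial cut-off on the $r$-tube with gradient $O(1/r)$.

The new derivative is a bounded term plus a rank-one term of norm $O(1/r)$. So the Jacobian is $O(1/r)$, and **the volume changes by $O(r^{n-2})$**. This estimate is uniform in compact families, including the family that gradually switches on the change.

A point of the tube can reach its boundary along a path of image length at most $\sup|v|+O(r)$. A path with endpoints outside sufficiently thin disjoint tubes can be rerouted around them, at most doubling its length in the background metric.

### 7.3. A limit with approximations of small volume

We construct maps $\Phi_t:M\to\ell^2$, continuous in $(x,t)\in M\times[0,1]$ and smooth on
$$\Omega=M\times[0,1]-Z\times\{1\}.$$
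They will have these properties:

- **(a)** $\operatorname{vol}\Phi_t<1$ for $t<1$.
- **(b)** For each $t_0<1$, the maps $\Phi_t$ with $t\le t_0$ have rank less than $n$ outside a common compact subset of $O$.
- **(c)** $\Phi_1=\Phi q$ for an embedding $\Phi$ of $X$, and the intrinsic metric $d$ of $\Phi(X)$ induces the topology of $X$.

Write $Z$ as an inverse limit of polyhedra of dimension at most $n-2$, starting with a point. Their mapping telescope, compactified by $Z$, is an absolute retract $T$ that can be instantly deformed off $Z$. So the identity of $Z$ extends to a map $e:M\times[0,1]\to T$ with $e(\Omega)\subset T-Z$.

Embed $Y$ in $\ell^2$, and extend $Z\to Y\subset\ell^2$ to $\phi:T\to\ell^2$. Choose a locally finite open cover $\{V\}$ of $T-Z$, of multiplicity at most $n$, whose mesh tends to zero near $Z$. Choose points $x_V\in V$ and a smooth partition of unity $\chi_V$ subordinate to the sets $e^{-1}V$. Put
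$$F=\sum_V\chi_V\,\phi(x_V).$$
This map extends continuously over $Z\times\{1\}$ and has rank at most $n-1$. The map $F_1$ factors through $X$.

Next we add shortcuts. Choose a metric $d_0$ on $X$ for which $F_1$ is 1-Lipschitz, and a Riemannian metric $g_O$ on $O$ with the same property. Put
$$X_i=\{x:d_0(x,Y)\le2^{-i}\}.$$
Choose a finite $2^{-i}$-net $E_i\subset O$ for $X_i$. Require also that each point of $X_i-X_{i+1}$ be within $2^{-i}$ of one point of $E_i$ in both metrics.

For each pair $x\in E_i$, $y\in E_i\cup E_{i+1}$ with $d_0(x,y)\le2^{4-i}$, choose an arc in $O$ with endpoints extremely close to $x$ and $y$. The arcs can be chosen disjoint, with $d_0$-diameters tending to zero. They form a locally finite family in $O$.

Modify $F_1$ to be a straight segment on each arc. Switch on these modifications as $t\to1$, with only finitely many active before any $t_0<1$. By §7.2, their total volume cost can be made less than $1/2$. Their displacements tend to zero, so continuity is preserved.

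Finally, choose countably many compactly supported smooth functions on $O$ that separate points and have no common zero. Add them in new orthogonal coordinates, with small positive coefficients, switching them on in the same way. Choose the coefficients successively so that continuity is preserved and the total volume cost is less than $1/2$. Require also that the added map be 1-Lipschitz for $g_O$ and add less than $2^{-i}$ to each arc of level $i$.

The resulting $\Phi_t$ satisfy (a) and (b), and $\Phi$ is an embedding. It remains to check the intrinsic topology.

Each chosen pair of level $i$ is joined by a path of length $O(2^{-i})$. A point of $X_i-Y$ lies in some layer $X_j-X_{j+1}$. From it, leave any tube containing it, go to $E_j$, and descend through $E_{j-1},\dots,E_i$. For a point of $Y$, use an infinite chain of net points converging to it.

Thus every point of $X_i$ is joined to a point of $E_i$ within $d_0$-distance $2^{2-i}$, by a path whose length tends to zero uniformly with $i$. If two points of $X_i$ are $2^{-i}$-close, their points in $E_i$ form a chosen pair. This proves compatibility of $d$ with the topology along $Y$. On $O$ it follows from smoothness. So (c) holds.

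### 7.4. Transfer to $N$

Over $O$, the map $q'$ is a cell-like map between $n$-manifolds. Since $n\ge5$, it can be approximated, with any positive continuous error bound, by a homeomorphism [Si]. That homeomorphism can in turn be approximated by a locally bi-Lipschitz one (Sullivan; see [TV]). Let the error tend to zero near $Y$. We may then assume that $q'$ restricts to a locally bi-Lipschitz homeomorphism $h$ over $O$.

The relative lifting property on $N\times[0,1)$ gives maps $h_t:N\to M$ with $qh_t\to q'$. We require $h_t=h$ over a neighbourhood of the compact set in (b). If the lifts are sufficiently accurate, no other points map into that compact set. Hence
$$\operatorname{vol}(\Phi_th_t)=\operatorname{vol}\Phi_t<1.$$

Interpolating between $h$ and a smooth approximate lift makes $t\mapsto h_t$ continuous in the Lipschitz norm. On compact parameter intervals the maps $\Phi_th_t$ have finite-dimensional range, and volume is continuous in $W^{1,n}$. We can therefore smooth this family while preserving the strict volume bound and the uniform convergence to $\Phi q'$.

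### 7.5. The metrics

The remaining argument is the same for $M$ and $N$, so we write it for $M$. Fix a background metric $g_0$. Cover $[0,1)$ by consecutive compact intervals $I_i$.

For each $i$, choose a finite net in $M$ that is $2^{-i}$-dense for a multiple of $g_0$ dominating $g_0$ and all pull-back metrics $\Phi_t^*\langle\, ,\rangle$ with $t\in I_i$. For each pair of net points, approximately lift a $d$-geodesic between their images to an embedded arc. Perturb the arcs to be disjoint.

Using §7.2, modify $\Phi_t$ along these arcs so that, for $t\in I_i$, it follows smooth approximations to the geodesics. Switch the changes on and off in the neighbouring intervals. Their displacements tend to zero, and the volumes stay below one. Define
$$g_t=\Phi_t^*\langle\, ,\rangle+\eta(t)g_0,$$
where $\eta(t)>0$ is so small that the volume bound and length estimates persist.

The nets and shortcuts give, uniformly in $x,y$,
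$$d_{g_t}(x,y)\le d(qx,qy)+o(1).$$
The reverse inequality follows from compactness and lower semicontinuity of length. Indeed, the $\Phi_t$-images of paths of bounded $g_t$-length subconverge, as $t\to1$, to paths in $\Phi(X)$. Thus $d_{g_t}\to q^*d$ uniformly, and $(M,g_t)\to(X,d)$.

It remains to find a contractibility function. Given $\epsilon>0$, cell-likeness and compactness give $r>0$ such that $q^{-1}B(x,2r)$ contracts in $q^{-1}B(x,\epsilon/2)$ for every $x\in X$. For $t$ near one, every $g_t$-ball of radius $r$ therefore contracts in the concentric $\epsilon$-ball. The remaining metrics form a compact smooth family, so the same holds for them after decreasing $r$.

This gives a contractibility function for each of the two paths. Their maximum is a common one. ∎
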